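\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}
\newtheorem*{notation}{Notation}
\newtheorem*{assA}{Assumption A}
\newtheorem*{assS}{Assumption S}
\newtheorem*{assH}{Assumption H$(s)$}
\newtheorem*{assE}{Assumption E}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{OPTIMAL RATES FOR SEMIPARAMETRIC DYNAMIC BINARY CHOICE PANEL DATA MODELS}
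\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the distribution-free dynamic binary choice model with fixed effects of Honor\'e and Kyriazidou (2000). Ouyang and Yang (2025) estimate it at rates that do not depend on the number of regressors. They need four periods after the initial one and restrictions on the serial dependence of the regressors, and their state dependence estimator converges more slowly than $n^{-1/4}$. We show that three periods suffice and that serial dependence need not be restricted. If the underlying densities have smoothness $s\geq0$, a kernel minimum distance estimator of all the coefficients converges at the rate $n^{-(s+1)/(2s+4)}$, for any number of regressors. With one continuous derivative, it is cube-root consistent and asymptotically normal. A matching minimax lower bound shows that the rate is optimal for every $s$. With two periods, identification can fail.

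\bigskip
\noindent{\small\emph{JEL classification codes}: C14, C23, C35.}

\noindent{\small\emph{Keywords}: Dynamic binary choice; Fixed effects; Index matching; Minimum distance; Minimax rate}
\end{abstract}

\section{Introduction}

This paper asks how accurately one can estimate $\theta\equiv(\beta',\gamma)'$ in the model
\begin{equation}\label{model}
y_{it}=1\left[x_{it}'\beta+\gamma y_{it-1}+\alpha_i-\epsilon_{it}>0\right],\qquad i=1,\dots,n,\quad t=1,\dots,T,
\end{equation}
when $T$ is fixed and the error distribution is unknown. The $K$ regressors $x_{it}$ and the outcomes, including $y_{i0}$, are observed. The fixed effect $\alpha_i$ may depend on the regressors and on $y_{i0}$. Given $\alpha_i$, the errors are i.i.d.\ over time and independent of the regressors and of $y_{i0}$.

With logistic errors, $\theta$ can be estimated at the parametric rate (Honor\'e and Weidner, 2025). The distribution-free case was first treated by Honor\'e and Kyriazidou (2000, HK below), who adapt the maximum score method of Manski (1987). They use $T=3$ and compare two choice sequences among individuals with $x_{i2}\approx x_{i3}$. With $k$ continuous regressors and bandwidth $h$, the resulting rate is $(nh^k)^{-1/3}$ (Seo and Otsu, 2018).

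The work closest to ours is Ouyang and Yang (2025, OY below), who remove the dependence on $k$. They require $T\geq4$. They also require either that the regressors be i.i.d.\ over time given $\alpha_i$ (their Assumption SI), or that the indices $x_{it}'\beta$ be exchangeable and the errors satisfy a monotone hazard condition (their Assumption SD). By their Theorem 4.1, $\beta$ is then estimated at the rate $n^{-1/3}$ and $\gamma$ at the rate $(nh)^{-1/3}$ with $nh^4\to0$, which is slower than $n^{-1/4}$. Both limits are non-Gaussian. Dobronyi, Ouyang, and Yang (2023) instead use identification at infinity. Their method allows time trends, but it needs an unbounded regressor, and its rate is slower than $n^{-1/3}$ and depends on unknown tails.

Other papers impose an exclusion restriction (Honor\'e and Lewbel, 2002), or derive moment inequalities that in general identify a set. For the latter, see Aristodemou (2021), Pakes, Porter, Shepard, and Calder-Wang (2021), Khan, Ponomareva, and Tamer (2023), Mbakop (2023), and Gao and Wang (2024). We are not aware of an earlier determination of the optimal rate in model (\ref{model}).

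Our starting point is that HK's two choice sequences are ranked by two linear indices, whether or not anything is matched. The difference of their probabilities is a combination of the two indices with positive weights. We estimate $\theta$ by locating the set on which both indices vanish. This is a two-dimensional smoothing problem for every $K$, and it leads to the following results.
\begin{enumerate}
\item With $T=3$, and without SI or SD, all of $\theta$ can be estimated at the rate $n^{-(s+1)/(2s+4)}$, where $s\geq0$ is the smoothness of the underlying densities. Bounded densities give $n^{-1/4}$, which is already faster than OY's rate for $\gamma$. One continuous derivative, the order that OY assume, gives $n^{-1/3}$ and a centered normal limit. The rate approaches $n^{-1/2}$ as $s$ grows.
\item The rate is minimax optimal for every $s$ and $K$. For $T=3$, this holds separately for each bounded and sufficiently regular distribution of the regressors. For every $T\geq4$, it holds for least favorable distributions.
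\item With $T=2$ and bounded regressors, $\theta$ is not identified in general.
\end{enumerate}

Several ideas are borrowed. Gao and Li (2026) and Chen, Gao, and Wen (2025) study sign restrictions that involve several indices. For cross-sectional binary choice, Horowitz (1992, 1993) gains speed from smoothness and proves optimality, and Chen and Zhang (2015) turn the sign restriction into a local moment condition. Our continuum of instruments follows Bierens (1982) and Dom\'inguez and Lobato (2004). The lower bound builds on the observation that a change in $\theta$ can be absorbed by the distribution of $\alpha$ when the choice probabilities are linearly independent functions of $\alpha$ (Chamberlain, 2010; see also Bonhomme, 2012). We determine where this independence fails and how fast it degenerates.

Section \ref{sec:id} treats identification and Section \ref{sec:est} defines the estimator. Section \ref{sec:asy} gives the upper and lower bounds, Section \ref{sec:inf} gives standard errors, and Section \ref{sec:con} concludes. Proofs are in the Appendices.

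\begin{notation}
We write $x_{rt}=x_r-x_t$, $x^T=(x_1,\dots,x_T)$, and $w_t=x_t'\beta$, and drop the index $i$ where possible. The first coordinate of $x_{rt}$ is $x_{rt,1}$, and a tilde denotes a vector without its first coordinate. Also $v_+=\max(v,0)$. The $C^0$ norm is the supremum norm. For $s>0$ and $k=\lceil s\rceil-1$, the $C^s$ norm is the sum of the supremum norms of the derivatives up to order $k$ and the $(s-k)$-H\"older seminorms of those of order $k$. A \emph{structure} consists of $\theta$ and the joint distribution of $(x^T,y_0,\alpha,\epsilon^T)$.
\end{notation}

\section{Identification}\label{sec:id}

We keep the stochastic framework of HK and OY.

\begin{assA}
(a) Given $\alpha$, the errors $\epsilon_1,\dots,\epsilon_T$ are i.i.d.\ and independent of $(x^T,y_0)$. (b) $F_{\epsilon|\alpha}$ is absolutely continuous with support $\R$. (c) $\|\beta\|=1$, $\beta_1\neq0$, and $\tau\equiv(\tilde\beta',\gamma)'/\beta_1$ lies in a known compact set $\Theta\subset\R^K$ with nonempty interior.
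\end{assA}

Let $G_\alpha(u)=F_{\epsilon|\alpha}(u+\alpha)$. For $d=(d_0,d_3)\in\{0,1\}^2$ and $j\in\{0,1\}$, put
\[
a=G_\alpha(w_1+\gamma d_0),\qquad p_j=G_\alpha(w_2+\gamma j),\qquad q_j=G_\alpha(w_3+\gamma j).
\]
HK compare the sequences $(y_1,y_2,y_3)=(0,1,d_3)$ and $(1,0,d_3)$. The difference of their conditional probabilities is
\[
m_d\equiv\E\left[(y_2-y_1)1[y_3=d_3]\mid x^T,y_0=d_0,\alpha\right].
\]
The two indices that govern this difference are
\begin{equation}\label{Delta}
\Delta=(\Delta_1,\Delta_2)'\equiv\big(w_2-w_3,\ w_3-w_1+\gamma(d_3-d_0)\big)'.
\end{equation}

\begin{proposition}[Two-index ranking]\label{prop:rank}
Let $T\geq3$ and let Assumption A hold. Then
\begin{equation}\label{identity}
m_d=\begin{cases}
(1-a)q_1(p_0-q_0)+aq_0(p_1-q_1)+q_0(q_1-a),&d_3=1,\\
(1-a)(1-q_1)(p_0-q_0)+a(1-q_0)(p_1-q_1)+(1-q_1)(q_0-a),&d_3=0.
\end{cases}
\end{equation}
Hence $m_d\geq0$ if $\Delta_1,\Delta_2\geq0$, and $m_d\leq0$ if $\Delta_1,\Delta_2\leq0$.
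\end{proposition}

HK's inequality is the case $\Delta_1=0$. To impose $\Delta_1=0$, one must either match all the regressors or know $\beta$, and OY use SI or SD to learn $\beta$ first. Identity (\ref{identity}) also describes what happens when a wrong index is matched. This allows us to search over $\beta$ and $\gamma$ together.

To state the remaining conditions, define
\[
e=\begin{pmatrix}x_{23,1}\\x_{31,1}\end{pmatrix},\qquad z=(\tilde x_1,\tilde x_2,x_3),\qquad
M=M(z,d)=\begin{pmatrix}\tilde x_{23}'&0\\ \tilde x_{31}'&d_3-d_0\end{pmatrix}.
\]
Then $(e,z)$ is a reparametrization of $(x_1,x_2,x_3)$, and $\Delta=\beta_1(e+M\tau)$. Fix a bounded set $\cZ$ with $P(z\in\cZ)>0$; only observations with $z\in\cZ$ are used. Let $\cE\subset\R^2$ be a bounded open convex set that contains the closure of
\[
\{-M(z,d)\vartheta:\ z\in\cZ,\ d\in\{0,1\}^2,\ \vartheta\in\Theta\}.
\]
Let $R$ be an upper bound for $|w_t|+|\gamma|$ over $t\leq3$, $e\in\cE$, $z\in\cZ$, and the parameter space.

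\begin{assS}
(a) For $z\in\cZ$, the vector $e$ has a conditional density $f(e|z)$. (b) For each nonzero $b\in\R^{K-1}$, the support of $(\tilde x_{23}'b,\tilde x_{31}'b)$ given $z\in\cZ$ contains a point $(v_1,v_2)\neq0$ with $v_1v_2\geq0$.
\end{assS}

Only one regressor has to be continuous. Part (b) is the rank condition. It asks that $\tilde x_3'b$ can lie weakly between two distinct values $\tilde x_1'b$ and $\tilde x_2'b$. It holds in HK's setting, where the support of $(\tilde x_{23},\tilde x_{31})$ contains points $(0,v)$ whose components $v$ span $\R^{K-1}$. It also holds under SI and the usual full rank condition, if $\cZ$ is a large ball. The support of $(x_1,x_2,x_3)$ is then invariant under permutations, so the median of the three values can be placed in period 3. A deterministic time trend violates (b).

For the next assumption, let $\Pi_{d_0}(\cdot|e,z)=f(e|z)P(\alpha\in\cdot\,,\,y_0=d_0\mid e,z)$. We regard it as a function of $e$ with values in the finite signed measures, normed by total variation.

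\begin{assH}
There is a constant $L$ for which the following hold.
\begin{enumerate}
\item[(a)] For all $\alpha$, the $C^s(\R)$ norm of $G_\alpha'$ is at most $L$. For all $z\in\cZ$ and both values of $d_0$, the $C^s(\cE)$ norm of $e\mapsto\Pi_{d_0}(\cdot|e,z)$ is at most $L$.
\item[(b)] There are $d_0^*\in\{0,1\}$ and a set $\mathcal A$ such that $G_\alpha'\geq1/L$ on $[-R-1,R+1]$ for $\alpha\in\mathcal A$, and $\Pi_{d_0^*}(\mathcal A|e,z)\geq1/L$ for $e\in\cE$ and $z\in\cZ$.
\end{enumerate}
\end{assH}

For $s=0$, part (a) only bounds the densities of $\epsilon_t$ and $e$. It does not restrict how $(\alpha,y_0)$ depends on the regressors. Part (b) is a nondegeneracy condition on a bounded region. In particular, $e$ must have positive density on $\cE$. Neither unbounded support nor any moment of the regressors is needed.

\begin{theorem}[Identification of $\theta$]\label{thm:id}
Let $T\geq3$. Two structures that satisfy Assumptions A, S, and H$(0)$ and give the same distribution of $(y_0,y^3,x^3)$ have the same $\theta$.
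\end{theorem}

The number of periods cannot be reduced, even under arbitrarily strong smoothness.

\begin{proposition}[Two periods]\label{prop:two}
Let $T=2$. Fix any distribution of the regressors with bounded support, and any $\theta^0$ with $\gamma^0\neq0$. For every $\theta$ in the parameter space close enough to $\theta^0$, there are two structures with parameters $\theta$ and $\theta^0$ that satisfy Assumption A and give the same distribution of the data. In both, $\alpha$ takes finitely many values, the error densities are positive and infinitely differentiable, and the probabilities $P(\alpha|x^T,y_0)$ are positive and infinitely differentiable in $x^T$.
\end{proposition}

\subsection{Identification with Exchangeable Regressors}

If one is willing to assume a condition like SI, three periods suffice and matching can be avoided altogether.

\begin{assE}
(a) $(x_1,x_2,x_3,y_0,\alpha)$ and $(x_1,x_3,x_2,y_0,\alpha)$ have the same distribution. (b) Given $(\tilde x_{31},y_0)$, the variable $x_{31,1}$ has an a.e.\ positive density on $\R$. The support of $x_{31}$ lies in no proper linear subspace.
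\end{assE}

Part (a) holds if the regressors are i.i.d.\ over time given $(\alpha,y_0)$. Define $x_*=x_3$ if $y_2=y_3$, and $x_*=x_2$ otherwise.

\begin{proposition}\label{prop:exch}
Let $T\geq3$ and let Assumptions A and E hold. Then $\theta$ is the unique maximizer, over $\|b\|=1$ and $r\in\R$, of
\[
Q_*(b,r)=\E\left[(y_2-y_1)\sgn\big((x_*-x_1)'b+r(y_3-y_0)\big)\right].
\]
\end{proposition}

The sample analogue of $Q_*$ is an ordinary maximum score criterion for $\beta$ and $\gamma$ jointly, with no bandwidth. We do not use Assumption E again.

\section{Estimation}\label{sec:est}

By Proposition \ref{prop:rank}, the mean of $y_2-y_1$ given $(x^3,y_0,y_3)$ is zero where $e+M\tau=0$. We therefore look for the $\vartheta$ at which $y_2-y_1$, localized near $e+M\vartheta=0$, is orthogonal to all functions of $\omega\equiv(\tilde x_{23},\tilde x_{31},y_0,y_3)$.

Let $\cK$ be a kernel on $\R^2$, let $h=h_n$ be a bandwidth, and write $M_i=M(z_i,(y_{i0},y_{i3}))$. Define
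\[
\xi_i(\vartheta)=1[z_i\in\cZ]\,(y_{i2}-y_{i1})\,\frac1{h^2}\cK\Big(\frac{e_i+M_i\vartheta}{h}\Big),\qquad
k(\omega,\bar\omega)=\exp\big(-\|\omega-\bar\omega\|^2/2\big).
\]
The estimator of $\tau$ is any measurable minimizer
\begin{equation}\label{tauhat}
\hat\tau\in\arg\min_{\vartheta\in\Theta}Q_n(\vartheta),\qquad
Q_n(\vartheta)=\frac1{n^2}\sum_{i=1}^n\sum_{j=1}^n\xi_i(\vartheta)\xi_j(\vartheta)k(\omega_i,\omega_j).
\end{equation}
The function $k$ has no shrinking bandwidth, so smoothing takes place in two dimensions only.

It remains to estimate $\varsigma\equiv\sgn(\beta_1)$. Let $\psi(v)=\min(v_1,v_2,1)_+-\min(-v_1,-v_2,1)_+$. Set $\hat\varsigma=1$ if
\begin{equation}\label{signhat}
\frac1n\sum_{i=1}^n1[z_i\in\cZ](y_{i2}-y_{i1})\psi(e_i+M_i\hat\tau)\geq0,
\end{equation}
and $\hat\varsigma=-1$ otherwise. Finally, let
\[
\hat\theta=\hat\varsigma\,\pi(\hat\tau),\qquad \pi(\vartheta)\equiv(1,\vartheta')'\big/\|(1,\vartheta_1,\dots,\vartheta_{K-1})\|.
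\]
Note that $\theta=\varsigma\pi(\tau)$. When $T>3$, the estimator uses the first three periods.

\section{Asymptotic Properties}\label{sec:asy}

We impose the following conditions on the sample and the tuning parameters.

\begin{assumption}\label{a:iid}
The observations $(y_{i0},y_i^T,x_i^T)$ are i.i.d.\ across $i$.
\end{assumption}

\begin{assumption}\label{a:kernel}
$\cK$ is twice continuously differentiable, is supported in the unit disk, and integrates to one. If $s=0$, then $\cK\geq0$. If $s>0$, all moments of $\cK$ of orders $1,\dots,\lfloor s\rfloor+1$ vanish.
\end{assumption}

\begin{assumption}\label{a:h}
$h\to0$ and $\liminf_n nh^4>0$.
\end{assumption}

Fix a distribution $F_x$ of $x^T$ that satisfies Assumption S. Let $\cP=\cP(s,L,F_x)$ be the set of structures with this regressor distribution that satisfy Assumptions A and H$(s)$ with constant $L$.

\begin{theorem}\label{thm:upper}
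Let $T\geq3$ and $s\geq0$, and let Assumptions \ref{a:iid}--\ref{a:h} hold.
\begin{enumerate}
\item There is a constant $C$ such that, for all large $n$,
\[
\sup_{\cP}\E\|\hat\theta-\theta\|^2\leq C\Big(h^{2s+2}+\frac1{nh^2}\Big).
\]
In particular, $h\asymp n^{-1/(2s+4)}$ gives $\hat\theta-\theta=O_P(n^{-(s+1)/(2s+4)})$, uniformly over $\cP$.
\item Let $s>0$, and fix a structure in $\cP$ with $\tau$ in the interior of $\Theta$. Suppose that either
\begin{enumerate}
\item[(i)] $nh^4\to\infty$ and $nh^{2s+4}\to0$; or
\item[(ii)] $s$ is an integer, $h\asymp n^{-1/(2s+4)}$, and the functions in H$(s)$(a) are $s$ times continuously differentiable.
\end{enumerate}
Then
\[
\sqrt{nh^2}\,(\hat\theta-\theta)\overset{d}{\to}N\big(0,\ \dot\pi(\tau)\,\Gamma^{-1}\Omega\Gamma^{-1}\,\dot\pi(\tau)'\big),
\]
where $\dot\pi$ is the Jacobian of $\pi$, and $\Gamma$ and $\Omega$ are the positive definite matrices in (\ref{GammaOmega}).
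\end{enumerate}
\end{theorem}

\begin{remark}
The constant $C$ may depend on $K$, but the exponent does not. For $s=1$, case (ii) gives a centered normal limit at the rate $n^{-1/3}$ for both $\beta$ and $\gamma$. OY's Assumption 3 likewise asks for densities with one bounded continuous derivative. The two sets of regularity conditions are not formally nested: H$(1)$ measures the derivative after integrating over $\alpha$, covers the initial condition, and states nondegeneracy explicitly.
\end{remark}

We now turn to optimality. Call $F_x$ \emph{$s$-regular} if
\begin{itemize}
\item it satisfies Assumption S and has bounded support;
\item $e$ has a uniformly bounded conditional density $f(e|z)$ for all $z$; and
\item uniformly in $z\in\cZ$, the function $f(\cdot|z)$ is bounded away from zero on $\cE$ and bounded in $C^s(\cE)$.
\end{itemize}
For example, take independent uniform regressors, with the first one supported on a long enough interval. For a coordinate $\theta_k$ of $\theta$, define the minimax risk
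\[
\mathcal R_n=\inf_{\check\theta_k}\ \sup_{\cP}\ \E(\check\theta_k-\theta_k)^2.
\]
The infimum is over all estimators. They may use all $T$ periods and may depend on $(s,L,F_x)$.

\begin{theorem}\label{thm:lower}
Let $s\geq0$, let $F_x$ be $s$-regular, and let Assumption \ref{a:iid} hold. Let $\theta_k$ be any of $\beta_2,\dots,\beta_K,\gamma$. Fix $\theta^0$ with $\gamma^0\neq0$ and $\tau^0$ in the interior of $\Theta$. If $L$ is large enough, there is $c>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item If $T=3$, then $\mathcal R_n^{1/2}\geq c\,n^{-(s+1)/(2s+4)}$.
\item The same bound holds for $T\geq4$ if $(x_4,\dots,x_T)$ is independent of $(x_1,x_2,x_3)$ and $|x_{tr}'\beta^0|\geq|\gamma^0|+1$ almost surely for all $t\geq4$ and $r<t$.
\item If $s=0$, $T\geq3$, and $(x_{1,1},\dots,x_{T,1})$ has a uniformly bounded density given the other regressors, then $\mathcal R_n^{1/2}\geq c\,\{n(\log n)^{T-3}\}^{-1/4}$.
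\end{enumerate}
\end{theorem}

\begin{remark}
For $T=3$, Theorems \ref{thm:upper} and \ref{thm:lower} give $\mathcal R_n^{1/2}\asymp n^{-(s+1)/(2s+4)}$ for every $s$-regular $F_x$. Part 2 shows that, for any $T$, no faster rate can be guaranteed under the assumptions of Theorem \ref{thm:upper}. Part 3 shows that for $s=0$, further periods improve the rate by at most a logarithmic factor, even if all the indices overlap.
\end{remark}

\section{Inference}\label{sec:inf}

Since the limit is normal, no resampling is needed. Let $\nabla\xi_i$ be the gradient of $\xi_i$ at $\hat\tau$, and define
\[
\hat\ell_i=-\frac1n\sum_{j=1}^n\nabla\xi_j\,k(\omega_i,\omega_j),\qquad
\hat\Gamma=-\frac1n\sum_{i=1}^n\hat\ell_i\,\nabla\xi_i',\qquad
\hat\Omega=\frac{h^2}{n}\sum_{i=1}^n\xi_i(\hat\tau)^2\hat\ell_i\hat\ell_i'.
\]

\begin{proposition}\label{prop:var}
Under the conditions of part 2 of Theorem \ref{thm:upper}, $\hat\Gamma\overset{P}{\to}\Gamma$ and $\hat\Omega\overset{P}{\to}\Omega$.
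\end{proposition}

Put $\hat V=\dot\pi(\hat\tau)\hat\Gamma^{-1}\hat\Omega\hat\Gamma^{-1}\dot\pi(\hat\tau)'$. The rows of $\dot\pi(\tau)$ that correspond to $\beta_2,\dots,\beta_K,\gamma$ are nonzero. For each of these coefficients, the interval $\hat\theta_k\pm1.96\{\hat V_{kk}/(nh^2)\}^{1/2}$ therefore has asymptotic coverage 95\%.

\section{Conclusions}\label{sec:con}

The curse of dimensionality in the HK model can be removed with three periods and without restricting the serial dependence of the regressors. The optimal rate is $n^{-(s+1)/(2s+4)}$, for the slope coefficients and for state dependence alike.

Some questions remain. For $T\geq4$ and $s>0$, we have proved the lower bound only for particular regressor distributions, so a faster rate is not ruled out when the indices of many periods overlap. Our bandwidth depends on $s$, and we have not studied its data-driven choice or the finite-sample behavior of the estimator.

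\appendix
\part*{\LARGE Appendices}

Appendix \ref{app:id} proves Propositions \ref{prop:rank} and \ref{prop:exch} and Theorem \ref{thm:id}. Appendix \ref{app:asy} proves Theorem \ref{thm:upper} and Proposition \ref{prop:var}. Appendix \ref{app:low} proves Theorem \ref{thm:lower} and Proposition \ref{prop:two}. The positive constants $c$ and $C$ may change between occurrences. They do not depend on $n$ or on the structure in $\cP$.

\section{Lemmas and Proofs for Identification}\label{app:id}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
Given $(x^T,y_0,\alpha)$, the outcomes form a Markov chain with $P(y_t=1|y_{t-1}=j)=G_\alpha(w_t+\gamma j)$. Thus
\begin{equation}\label{raw}
m_d=\begin{cases}(1-a)p_0q_1-a(1-p_1)q_0,&d_3=1,\\ (1-a)p_0(1-q_1)-a(1-p_1)(1-q_0),&d_3=0.\end{cases}
\end{equation}
Substituting $p_j=q_j+(p_j-q_j)$ gives (\ref{identity}). Since $G_\alpha$ is strictly increasing, $p_j-q_j$ has the sign of $\Delta_1$, and $q_{d_3}-a$ has the sign of $\Delta_2$.
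\end{proof}

Let $\nu$ be the product of the law of $z$, restricted to $\cZ$, and counting measure on $d\in\{0,1\}^2$. We view $M$ and $\omega$ as bounded functions of $(z,d)$. Let $\mathcal H$ be the $L^2$ space of the standard normal distribution on $\R^{\dim\omega}$, and let $\phi(\omega)\in\mathcal H$ be the function $v\mapsto\cos(v'\omega)+\sin(v'\omega)$. Then $\langle\phi(\omega),\phi(\bar\omega)\rangle=k(\omega,\bar\omega)$, and so
\[
Q_n(\vartheta)=\|\hat\Psi(\vartheta)\|^2,\qquad \hat\Psi(\vartheta)\equiv\frac1n\sum_{i=1}^n\xi_i(\vartheta)\phi(\omega_i).
\]
Write $\Psi_h=\E\hat\Psi$. Assumptions A, S, and H$(s)$ are in force in the next three lemmas.

\begin{lemma}\label{lem:rep}
There is an $\R^2$-valued function $\Lambda(e,z,d)$ such that
\begin{equation}\label{rep}
\E[(y_2-y_1)\varphi(e,z,y_0,y_3)]=\iint\varphi(e,z,d)\,(e+M\tau)'\Lambda(e,z,d)\,de\,d\nu
\end{equation}
for every bounded measurable $\varphi$ that vanishes unless $e\in\cE$ and $z\in\cZ$. Its $C^s(\cE)$ norm in $e$ is at most $C$. Both coordinates of $\varsigma\Lambda$ are at least $c$ when $d_0=d_0^*$. In case (ii) of Theorem \ref{thm:upper}, $\Lambda$ is $s$ times continuously differentiable in $e$.
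\end{lemma}

\begin{proof}
Write each of the differences $p_0-q_0$, $p_1-q_1$, and $q_{d_3}-a$ in (\ref{identity}) in the form
\[
G_\alpha(u)-G_\alpha(\bar u)=(u-\bar u)\int_0^1G_\alpha'\big(\bar u+v(u-\bar u)\big)\,dv.
\]
This gives $m_d=\Delta'H_\alpha(e,z,d)$, where each coordinate of $H_\alpha$ is a sum of products of values of $G_\alpha$, values of $1-G_\alpha$, and one such integral. For fixed $z$, all the arguments are affine in $e$. Hence $H_\alpha$ is nonnegative and is bounded in $C^s(\cE)$, uniformly in $\alpha$.

Equation (\ref{rep}) holds with $\Lambda=\beta_1\int H_\alpha\,\Pi_{d_0}(d\alpha|e,z)$. The smoothness claims follow from H$(s)$(a), the product rule, and dominated convergence. For $\alpha\in\mathcal A$, H$(s)$(b) gives $1/L\leq G_\alpha\leq1-1/L$ on $[-R,R]$, so both coordinates of $H_\alpha$ are at least $c$. Finally, $\Pi_{d_0^*}(\mathcal A|e,z)\geq1/L$, and $|\beta_1|\geq c$ because $\Theta$ is compact.
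\end{proof}

\begin{lemma}\label{lem:rank}
Fix $0<c_0<C_0$. Let $\mathcal L$ be the set of measurable functions $\lambda(z,d)\in[-C_0,C_0]^2$ whose two coordinates are at least $c_0$ when $d_0=d_0^*$. Then
\[
\inf_{\lambda\in\mathcal L}\ \inf_{\|\delta\|=1}\Big\|\int\phi(\omega)\,\lambda'M\delta\,d\nu\Big\|>0.
\]
\end{lemma}

\begin{proof}
The set $\mathcal L$ is bounded, closed, and convex in $L^2(\nu)$, hence weakly compact. The norm of $\mathcal H$ is weakly lower semicontinuous, so the infimum is attained at some $(\lambda,\delta)$. Suppose it is zero. The even and odd parts of the integral are the cosine and sine transforms of a finite signed measure in $\omega$, so that measure vanishes. Since $M$ is a function of $\omega$,
\[
\bar\lambda(\omega)'M\delta=0\qquad\nu\text{-a.e.},
\]
where $\bar\lambda$ is the $\nu$-conditional mean of $\lambda$ given $\omega$. When $d_0=d_0^*$, we have $\bar\lambda\in[c_0,C_0]^2$.

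Write $\delta=(b',r)'$. If $b=0$, take $d=(d_0^*,1-d_0^*)$. Then $M\delta=(0,\pm1)'$, a contradiction. If $b\neq0$, take $d=(d_0^*,d_0^*)$, so that $M\delta=(\tilde x_{23}'b,\tilde x_{31}'b)'$. Let $v$ be the support point given by S(b). Then $|l'v|\geq c_0\|v\|$ for all $l\in[c_0,C_0]^2$. Hence $\bar\lambda'M\delta\neq0$ whenever $M\delta$ is close enough to $v$. This event has positive measure, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:mean}
Under Assumption \ref{a:kernel}, for small $h$ and all $\vartheta\in\Theta$,
\[
\Psi_h(\vartheta)=-J_h(\vartheta)(\vartheta-\tau)+b_h(\vartheta),
\]
where the linear map $J_h(\vartheta):\R^K\to\mathcal H$ satisfies $\|J_h(\vartheta)\delta\|\geq c\|\delta\|$, and $\|b_h(\vartheta)\|\leq Ch^{s+1}$.
\end{lemma}

\begin{proof}
The points $-M\vartheta$ are bounded away from the boundary of $\cE$, so (\ref{rep}) applies for small $h$. Substitute $e=-M\vartheta+hv$ and suppress the arguments $(z,d)$ of $\Lambda$. Since $e+M\tau=hv-M(\vartheta-\tau)$, the decomposition holds with
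\begin{align}
J_h(\vartheta)&=\int\phi(\omega)\Big\{\int\cK(v)\Lambda(-M\vartheta+hv)\,dv\Big\}'M\,d\nu,\label{Jh}\\
b_h(\vartheta)&=h\int\phi(\omega)\int\cK(v)\,v'\Lambda(-M\vartheta+hv)\,dv\,d\nu.\label{bh}
\end{align}
If $s=0$, the term in braces is an average of values of $\Lambda$. If $s>0$, it is within $Ch^{\min(s,1)}$ of $\Lambda(-M\vartheta)$. In both cases, $\varsigma$ times this term lies in a fixed set $\mathcal L$, and Lemma \ref{lem:rank} gives the bound on $J_h$.

The bound on $b_h$ is immediate for $s=0$. For $s>0$, expand $\Lambda$ at $-M\vartheta$ to order $\lceil s\rceil-1$. After multiplication by $v$, the polynomial terms have degrees $1,\dots,\lceil s\rceil$, so they integrate to zero against $\cK$. The remainder is at most $Ch^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:id}]
Apply Lemma \ref{lem:mean} with $s=0$. It shows that $\tau$ is the only $\vartheta\in\Theta$ with $\Psi_h(\vartheta)\to0$ as $h\to0$. Since $\Psi_h$ depends only on the distribution of the data, $\tau$ is identified.

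By Proposition \ref{prop:rank}, $\varsigma m_d\,\psi(e+M\tau)\geq0$ everywhere. Keep only the part of the expectation below on which $y_0=d_0^*$ and $e+M\tau$ lies in a small fixed disk around zero. Lemma \ref{lem:rep} then gives
\begin{equation}\label{sign}
\varsigma\,\E\big[1[z\in\cZ](y_2-y_1)\psi(e+M\tau)\big]\geq c.
\end{equation}
This identifies $\varsigma$, and hence $\theta=\varsigma\pi(\tau)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exch}]
Let $S_{tj}=\sgn(x_{t1}'b+r(j-y_0))$, and evaluate $a$ at $d_0=y_0$. We have $x_*=x_3$ on the sequences $011$ and $100$, and $x_*=x_2$ on $101$ and $010$. Therefore
\[
Q_*=\E\big[(1-a)p_0q_1S_{31}-a(1-p_1)q_0S_{21}+(1-a)p_0(1-q_1)S_{20}-a(1-p_1)(1-q_0)S_{30}\big].
\]
By E(a), we may interchange $x_2$ and $x_3$ in the second and third terms. This interchanges $p_j$ and $q_j$, and gives
\[
Q_*=\E\big[p_0(q_1-a)S_{31}+(1-p_1)(q_0-a)S_{30}\big].
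\]
The factor $q_j-a$ has the sign of $x_{31}'\beta+\gamma(j-y_0)$, which is almost surely nonzero. So $(b,r)$ is a maximizer if and only if $S_{3j}$ almost surely equals that sign for both values of $j$.

Take $j=y_0$. The support condition in E(b) forces $b_1\beta_1>0$ and $\tilde x_{31}'(\tilde b/b_1-\tilde\beta/\beta_1)=0$ almost surely. The rank condition and the normalization then give $b=\beta$. Taking $j=1-y_0$ and using the support condition again gives $r=\gamma$.
\end{proof}

\section{Lemmas and Proofs for Asymptotics}\label{app:asy}

Let $Z_n=\hat\Psi-\Psi_h$ and $r_n=(nh^2)^{-1/2}$. We use two standard inequalities. The first is Rosenthal's inequality in a Hilbert space (Pinelis, 1994): for i.i.d.\ centered $X_i$ and $p\geq2$,
\[
\E\Big\|\sum_{i=1}^nX_i\Big\|^p\leq C_p\big\{(n\E\|X_1\|^2)^{p/2}+n\E\|X_1\|^p\big\}.
\]
The second is Morrey's inequality (Evans, 2010, Section 5.6): for a continuously differentiable $F$ on a ball $B\subset\R^K$ of radius $h$, and $p>K$,
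\[
\sup_B\|F\|^p\leq\frac{C_{p,K}}{|B|}\int_B\big(\|F\|^p+h^p\|\nabla F\|^p\big).
\]
It extends to $\mathcal H$-valued $F$ by taking inner products with unit vectors.

\begin{lemma}\label{lem:max}
Let $p=K+3$. Under the conditions of Theorem \ref{thm:upper}, for large $n$ and every ball $B$ of radius $h$ centered in $\Theta$,
\[
\E\sup_B\|Z_n\|^p+\E\sup_B\|h\nabla Z_n\|^p\leq Cr_n^p.
\]
\end{lemma}

\begin{proof}
For $j=0,1,2$ and $\vartheta\in B$,
\[
\|h^j\nabla^j\xi_i(\vartheta)\|\leq Ch^{-2}\,1[z_i\in\cZ,\ \|e_i+M_i\vartheta\|\leq h].
\]
The density $f(e|z)$ is bounded on $\cE$, and $M_i$ takes at most three values given $z_i$. So the event on the right has probability at most $Ch^2$. Since $\|\phi\|=1$ and $nh^2\geq1$ for large $n$, Rosenthal's inequality gives
\[
\E\|h^j\nabla^jZ_n(\vartheta)\|^p\leq C\{(nh^2)^{-p/2}+(nh^2)^{1-p}\}\leq Cr_n^p.
\]
Apply Morrey's inequality to $Z_n$ and $h\nabla Z_n$, and take expectations.
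\end{proof}

For $s>0$, define
\[
J=\int\phi(\omega)\,\Lambda(-M\tau,z,d)'M\,d\nu,\qquad \ell(\omega)=J^*\phi(\omega),
\]
where $J^*$ is the adjoint of $J$. Let $\zeta(e,z,d)=f(e|z)P(y_1\neq y_2,\,y_0=d_0,\,y_3=d_3\mid e,z)$. This is an integral of products of $G_\alpha$ and $1-G_\alpha$ against $\Pi_{d_0}$, so it is bounded and continuous in $e$. Set
\begin{equation}\label{GammaOmega}
\Gamma=J^*J,\qquad \Omega=\Big(\int\cK^2\Big)\int\ell(\omega)\ell(\omega)'\,\zeta(-M\tau,z,d)\,d\nu.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
\emph{Part 1.} Put $\delta_n=h^{s+1}+r_n$. Assumption \ref{a:h} gives $\delta_n\leq Ch$. Since $\|\hat\Psi(\hat\tau)\|\leq\|\hat\Psi(\tau)\|$, Lemma \ref{lem:mean} implies
\[
c\|\hat\tau-\tau\|\leq Ch^{s+1}+\|Z_n(\hat\tau)\|+\|Z_n(\tau)\|.
\]
Let $A$ exceed a large fixed constant. On the event $A\delta_n<\|\hat\tau-\tau\|\leq2A\delta_n$, it follows that
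\[
\sup\{\|Z_n(\vartheta)\|:\ \vartheta\in\Theta,\ \|\vartheta-\tau\|\leq2A\delta_n\}\geq cA\delta_n.
\]
This set of $\vartheta$ is covered by $CA^K$ balls of radius $h$ centered in $\Theta$. By Lemma \ref{lem:max} and Markov's inequality, the event has probability at most $CA^{K-p}=CA^{-3}$. Summing over $A,2A,4A,\dots$ gives $P(\|\hat\tau-\tau\|>A\delta_n)\leq CA^{-3}$. Hence $\E\|\hat\tau-\tau\|^2\leq C\delta_n^2$.

The function $\psi$ is bounded and Lipschitz. Replacing $\hat\tau$ by $\tau$ therefore changes the average in (\ref{signhat}) by at most $C\|\hat\tau-\tau\|$. By (\ref{sign}) and Chebyshev's inequality,
\[
P(\hat\varsigma\neq\varsigma)\leq C/n+P(\|\hat\tau-\tau\|>c)\leq C\delta_n^2.
\]
Part 1 follows because $\pi$ is bounded and Lipschitz on $\Theta$.

\emph{Part 2.} In both cases $h^{s+1}=O(r_n)$ and $r_n=o(h)$. By part 1, $\hat\delta\equiv(\hat\tau-\tau)/r_n=O_P(1)$.

Let $\vartheta_n\to\tau$ be any sequence in $\Theta$. Continuity of $\Lambda$ and (\ref{Jh}) give $J_h(\vartheta_n)\to J$. Moreover, $b_h(\vartheta_n)=o(r_n)$. In case (i), this follows from Lemma \ref{lem:mean}. In case (ii), expand $\Lambda$ in (\ref{bh}) to order $s$. The polynomial terms integrate to zero by Assumption \ref{a:kernel}. The remainder divided by $h^s$ is bounded, and it tends to zero pointwise because the derivatives of order $s$ are continuous. Dominated convergence gives $b_h(\vartheta_n)=o(h^{s+1})$.

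By the gradient bound in Lemma \ref{lem:max}, $\|Z_n(\tau+r_n\delta)-Z_n(\tau)\|=O_P(r_n^2/h)=o_P(r_n)$, uniformly over bounded sets of $\delta$. With $W_n=Z_n(\tau)/r_n=O_P(1)$, we conclude that
\[
r_n^{-1}\hat\Psi(\tau+r_n\delta)=W_n-J\delta+o_P(1),
\]
uniformly over such sets.

The matrix $\Gamma$ is positive definite by Lemma \ref{lem:rank}. Put $\delta^*=\Gamma^{-1}J^*W_n=O_P(1)$. With probability tending to one, $\tau+r_n\delta^*\in\Theta$. The definition of $\hat\tau$ then gives $\|W_n-J\hat\delta\|\leq\|W_n-J\delta^*\|+o_P(1)$. Since $W_n-J\delta^*$ is orthogonal to the range of $J$, we get $\|J(\hat\delta-\delta^*)\|=o_P(1)$, and so $\hat\delta=\delta^*+o_P(1)$. Next,
\[
J^*W_n=\frac h{\sqrt n}\sum_{i=1}^n\big\{\xi_i(\tau)\ell(\omega_i)-\E[\xi_i(\tau)\ell(\omega_i)]\big\}.
\]
After scaling, each summand is bounded by $Cr_n\to0$. The expectation inside the braces is bounded, and a change of variables gives $h^2\E[\xi_i(\tau)^2\ell(\omega_i)\ell(\omega_i)']\to\Omega$. Lindeberg's theorem yields $J^*W_n\overset d\to N(0,\Omega)$. The stated limit follows from the delta method and $P(\hat\varsigma=\varsigma)\to1$.

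Finally, suppose $\delta'\Omega\delta=0$. Then $\delta'\ell(\omega)=0$ for $\nu$-almost all $(z,d)$ with $\zeta(-M\tau,z,d)>0$. Where $\zeta$ vanishes, so does $\Pi_{d_0}$, by A(b), and hence so does $\Lambda$. Therefore $\delta'\Gamma\delta=\int\delta'\ell(\omega)\,\Lambda(-M\tau)'M\delta\,d\nu=0$, which forces $\delta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}]
Let $\hat J=-\nabla\hat\Psi(\hat\tau)$. Then $\hat\Gamma=\hat J^*\hat J$ and $\hat\ell_i=\hat J^*\phi(\omega_i)$. Lemma \ref{lem:max} gives $\nabla Z_n(\hat\tau)=O_P(r_n/h)=o_P(1)$. By (\ref{rep}),
\[
\nabla\Psi_h(\vartheta)=\int\phi(\omega)\int\Big(v-\frac{M(\vartheta-\tau)}h\Big)'\Lambda(-M\vartheta+hv)\,\nabla\cK(v)'M\,dv\,d\nu.
\]
Since $\int v\,\nabla\cK(v)'dv=-I_2$, this tends to $-J$ whenever $\vartheta-\tau=o(h)$. Hence $\hat J\overset P\to J$. It follows that $\hat\Gamma\overset P\to\Gamma$ and $\max_i\|\hat\ell_i-\ell(\omega_i)\|=o_P(1)$.

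Let $N_n=(nh^2)^{-1}\sum_i1[z_i\in\cZ,\ \|e_i+M_i\tau\|\leq2h]$, which is $O_P(1)$. With probability tending to one, replacing $(\hat\tau,\hat\ell_i)$ by $(\tau,\ell(\omega_i))$ changes $\hat\Omega$ by at most
\[
CN_n\big(\|\hat\tau-\tau\|/h+\|\hat J-J\|\big)=o_P(1).
\]
The resulting average has mean $\Omega+o(1)$ and variance $O(r_n^2)$.
\end{proof}

\section{Lemmas and Proofs for the Lower Bounds}\label{app:low}

We change $\theta$ by $\delta$ and offset the change by reweighting the values of $\alpha$. Lemma \ref{lem:poly} shows that this is possible except near a set of codimension two. Lemma \ref{lem:weights} supplies weights that are smooth in the regressors.

Fix $y_0=d_0$ and $\gamma\neq0$. For a real array $p=(p_{t,j})_{t\leq T,\,j\in\{0,1\}}$, define $\Phi(p)\in\R^{2^T}$ by
\[
\Phi_y(p)=\prod_{t=1}^Tp_{t,y_{t-1}}^{\,y_t}(1-p_{t,y_{t-1}})^{1-y_t},\qquad y\in\{0,1\}^T.
\]
For $\mu\in\R^{2^T}$, let $P_\mu=\mu'\Phi$. This polynomial has degree at most $T$ and is affine in each \emph{block} $(p_{t,0},p_{t,1})$. The \emph{nodes} are the numbers $u_{t,j}=w_t+\gamma j$. For a function $g$, write $g(u)$ for the array $(g(u_{t,j}))$.

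Let $\mathcal G$ be the space of polynomials of degree at most $2T-1$, with the Euclidean norm on coefficients, and put
\[
|\mu|_w=\sup\{|P_\mu(g(u))|:\ g\in\mathcal G,\ \|g\|\leq1\}.
\]
The map $g\mapsto P_\mu(g(u))$ is a polynomial of degree at most $T$ in the coefficients of $g$, and all norms on the space of such polynomials are equivalent. We may therefore replace the unit ball by any other fixed ball, or by any fixed product grid with $T+1$ points in each coordinate. This changes $|\mu|_w$ by factors bounded independently of $(\mu,w)$.

By interpolation, $|\mu|_w=0$ if and only if $P_\mu$ vanishes identically after the variables with equal nodes are identified. Note that $p_{t,0}$ and $p_{t,1}$ are never identified.

\begin{lemma}\label{lem:poly}
Let $w=(w_1,\dots,w_T)$ range over a bounded set.
\begin{enumerate}
\item[(i)] Let $T\geq2$ and $r<t$. Consider the arrays $p$ whose blocks $r$ and $t$ agree with $g(u)$ for some $g\in\mathcal G$ with $\|g\|\leq1$, and whose other blocks are arbitrary in $[0,1]^2$. The supremum of $|P_\mu(p)|$ over these arrays is at least $c\|\mu\|$.
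\item[(ii)] Let $T=3$ and $\varrho(w)=\min_{d_3}\|\Delta\|$, with $\Delta$ as in (\ref{Delta}). Then $|\mu|_w\geq c\varrho(w)\|\mu\|$.
\item[(iii)] The bound in (ii) also holds for $T\geq4$, provided $|w_t-w_r|\geq|\gamma|+1$ for all $t\geq4$ and $r<t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The supremum is continuous in $(\mu,w)$. By compactness, it suffices to show that it vanishes only if $\mu=0$.

First let $T=2$. In the notation of Section \ref{sec:id}, $P_\mu=(1-a)f_1(p_0)+af_2(p_1)$, where $f_1$ and $f_2$ are affine, and both are zero only if $\mu=0$. The variable $a$ is identified with at most one of $p_0$ and $p_1$. If it is not identified with $p_1$, setting $a=1$ gives $f_2=0$, and then $f_1=0$. If it is not identified with $p_0$, set $a=0$ instead.

For general $T$, fix a path $y$. For $l<r$ and $l>t$, set block $l$ equal to $(y_l,y_l)$. For $r<l<t$, set it equal to $(0,1)$ if $y_l=y_{l-1}$, and to $(1,0)$ otherwise. Only four paths remain. They are indexed by the outcomes in periods $r$ and $t$, and $y$ is one of them. Different outcomes in period $r$ lead to different states in period $t-1$. So $P_\mu$ reduces to a two-period polynomial whose coefficients are the four corresponding entries of $\mu$. Hence $\mu_y=0$.

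(ii) \emph{Step 1: the solutions of $|\mu|_w=0$.} Write $P_\mu=(1-a)U+aV$, where
\[
U=(1-p_0)f_1(q_0)+p_0f_2(q_1),\qquad V=(1-p_1)f_3(q_0)+p_1f_4(q_1),
\]
and the $f_j$ are affine. Suppose $P_\mu\equiv0$ after the identifications. If one of $U$ and $V$ vanishes identically, so does the other, and the case $T=2$ gives $\mu=0$. We also use the symmetry that relabels the outcomes 0 and 1. It maps $(a,p_0,p_1,q_0,q_1)$ to $(1-a,1-p_1,1-p_0,1-q_1,1-q_0)$.

Suppose $w_2\neq w_3$. Then at most one of $p_0$ and $p_1$ is identified with some $q_j$. By symmetry, assume that $p_1$ is not, so $U$ does not involve $p_1$. If $a$ is identified with $p_1$, setting it to zero gives $U\equiv0$. Otherwise $aV=-(1-a)U$ does not involve $p_1$. Then $f_3(q_0)\equiv f_4(q_1)$, so $V$ is constant, and setting $a=1$ gives $V=0$. In both cases $\mu=0$.

Suppose $w_2=w_3$, so that $q_j=p_j$. If $a$ is a separate variable, then $U\equiv0$ and $\mu=0$. If $a=p_0$, setting $p_0=0$ gives $f_1(0)=0$. Setting $p_0=1$ gives $(1-p_1)f_3(1)+p_1f_4(p_1)\equiv0$, so $f_3(1)=0$ and $f_4=0$. Write $f_1(v)=k_1v$ and $f_3(v)=k_3(1-v)$. Dividing $P_\mu$ by $p_0(1-p_0)$ leaves
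\[
k_1(1-p_0)+f_2(p_1)+k_3(1-p_1)\equiv0.
\]
Thus $k_1=0$ and $f_2(v)=-k_3(1-v)$, so $P_\mu$ is a multiple of the polynomial $m_d$ in (\ref{raw}) with $d_3=0$. The case $a=p_1$ is symmetric and gives $d_3=1$.

In summary, if $|\mu|_w=0$ and $\mu\neq0$, then $\Delta=0$ for one value of $d_3$, and $\mu$ is a multiple of the coefficient vector $\mu^d$ of the corresponding $m_d$.

\emph{Step 2: the bound.} Suppose it fails. Then there are unit vectors $\mu_k$ and points $w^k$ with $\varrho(w^k)>0$ and $|\mu_k|_{w^k}=o(\varrho(w^k))$. Pass to a convergent subsequence, with $w^k\to w^*$. Step 1 applies to the limit, and by symmetry we take $d_3=0$. After rescaling, $\mu_k=\mu^d+b_k$ with $b_k\perp\mu^d$ and $b_k\to0$. For large $k$, we have $\varrho(w^k)=\|\Delta^k\|$, where $\Delta^k$ is (\ref{Delta}) at $w^k$ with $d_3=0$.

Let $n_k=\|\Delta^k\|+\|b_k\|$. Along a further subsequence, $(\Delta^k,b_k)/n_k\to(\bar\Delta,\bar b)\neq0$. Fix $g$ with $\|g\|\leq1$, and put $g_j=g(w_3^*+\gamma j)$ and $\dot g_j=g'(w_3^*+\gamma j)$. Divide $P_{\mu_k}(g(u^k))$ by $n_k$ and let $k\to\infty$. By (\ref{identity}),
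\[
0=P_{\bar b}(g(u^*))+\big\{(1-g_0)(1-g_1)\dot g_0+g_0(1-g_0)\dot g_1\big\}\bar\Delta_1+(1-g_1)\dot g_0\bar\Delta_2.
\]
The first term depends only on $(g_0,g_1)$. By Hermite interpolation, $(g_0,g_1,\dot g_0,\dot g_1)$ ranges over a neighborhood of zero, so this is a polynomial identity. The coefficient of $\dot g_1$ gives $\bar\Delta_1=0$, and that of $\dot g_0$ then gives $\bar\Delta_2=0$. Hence $|\bar b|_{w^*}=0$. Since $\bar b\perp\mu^d$, Step 1 gives $\bar b=0$, a contradiction.

(iii) Fix $(y_4,\dots,y_T)$ and a polynomial $g$ of degree at most 5 with $\|g\|\leq1$. Add to $g$ a polynomial multiple of $v\mapsto\prod_{t\leq3}\prod_j(v-u_{t,j})$, chosen by Lagrange interpolation so that the sum equals $y_t$ at both nodes of each period $t\geq4$. The sum lies in $\mathcal G$. Its norm is bounded, because each later node is at distance at least $\min(1,|\gamma|)$ from every other node. At this sum, $P_\mu$ equals the three-period polynomial with coefficients $(\mu_{\cdot,y_4,\dots,y_T})$, evaluated at $g$. Apply (ii) and maximize over $(y_4,\dots,y_T)$.
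\end{proof}

\begin{lemma}\label{lem:weights}
Let $B$ be a matrix with $N$ columns, each summing to one, such that $\|B'\mu\|\geq\sigma\|\mu\|$ for all $\mu$. Let $D$ satisfy $\one'D=0$, and put $\bar B=B(I-\one\one'/N)$.
\begin{enumerate}
\item[(i)] If $\sigma>0$, then $\rho=\bar B'(\bar B\bar B'+\one\one')^{-1}D$ satisfies $\one'\rho=0$, $B\rho=D$, and $\|\rho\|\leq\|D\|/\sigma$.
\item[(ii)] If $\sigma\geq0$ and $0<h\leq1$, then $\rho_h=\bar B'(\bar B\bar B'+h^2I)^{-1}D$ satisfies $\one'\rho_h=0$ and
\[
\|D-B\rho_h\|\leq\frac{h^2}{\sigma^2+h^2}\|D\|.
\]
If $B$ and $D$ are functions of $x$ on a convex set, and they and their derivatives of each order are bounded, then $\|\rho_h\|_{C^s}\leq C_sh^{-1-s}$ for every $s\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $B'\one=\one$, $\bar B'\one=0$, and $\bar B\one=0$. So both vectors sum to zero, and $B$ and $\bar B$ agree on them. Let $\mu\perp\one$, and let $v$ be the mean of the entries of $B'\mu$. Then $\|\bar B'\mu\|=\|B'(\mu-v\one)\|\geq\sigma\|\mu\|$. Thus $\bar B\bar B'$ maps $\one^\perp$ into itself, with eigenvalues at least $\sigma^2$ there. This proves (i). It also proves the first bound in (ii), since $D-B\rho_h=h^2(\bar B\bar B'+h^2I)^{-1}D$.

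For the last claim, note that $\rho_h$ is the second block of $A^{-1}(D',0)'$, where
\[
A=\begin{pmatrix}hI&\bar B\\ \bar B'&-hI\end{pmatrix}.
\]
The matrix $A$ is symmetric and $A^2=\mathrm{diag}(\bar B\bar B'+h^2I,\ \bar B'\bar B+h^2I)$, so $\|A^{-1}\|\leq1/h$. Repeated use of $\partial A^{-1}=-A^{-1}(\partial A)A^{-1}$ bounds the derivatives of $\rho_h$ of order $k$ by $C_kh^{-1-k}$. Their increments are therefore at most $Ch^{-1-k}\min(1,\|x-\bar x\|/h)$, which gives the H\"older bound.
\end{proof}

\paragraph{A finite family of error distributions.}
Let $\mathcal I$ be a compact interval that contains, with a margin of $|\gamma^0|+1$, all nodes for $x^T$ in the support and $\theta$ near $\theta^0$. When $T\geq3$, let it also contain $[-R-1,R+1]$. Let $G^0$ be a CDF that is affine on $\mathcal I$, has a positive density on $\R$, and has bounded derivatives of all orders. Let $\chi$ be smooth, compactly supported, and equal to one on $\mathcal I$. For $g\in\mathcal G$ with coefficients in $\{0,\dots,T\}$, put
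\[
G^g=G^0+\varepsilon\chi g.
\]
For a small fixed $\varepsilon>0$, each $G^g$ is a CDF with a positive density. We call these functions \emph{types}, label them $G_\alpha$ for $\alpha=1,\dots,N$, and set $F_{\epsilon|\alpha}(v)=G_\alpha(v-\alpha)$.

Let $B_\theta=B_\theta(x^T,y_0)$ be the matrix with columns $\Phi(G_\alpha(u))$, where the nodes are computed at $\theta$. On $\mathcal I$, the types form a product grid in $\mathcal G$. Hence
\begin{equation}\label{grid}
\|B_{\theta^0}'\mu\|\geq c|\mu|_w.
\end{equation}

In all the structures below, $x^T\sim F_x$ and $y_0$ is an independent fair coin. We draw a type with probabilities that depend on $(x^T,y_0)$, and then draw i.i.d.\ errors from that type. So Assumption A holds. The conditional law of $y^T$ is $B_\theta$ times the vector of type probabilities.

\begin{proof}[Proof of Proposition \ref{prop:two}]
For $T=2$, Lemma \ref{lem:poly}(i) and (\ref{grid}) give $\|B_{\theta^0}'\mu\|\geq c\|\mu\|$. Apply Lemma \ref{lem:weights}(i) with $B=B_{\theta^0}$ and $D=(B_\theta-B_{\theta^0})\one/N$. The resulting $\rho$ is smooth in $x^T$, and $\|\rho\|\leq C\|\theta-\theta^0\|<1/N$ for $\theta$ near $\theta^0$. The parameter $\theta$ with type probabilities $\one/N$ and the parameter $\theta^0$ with type probabilities $\one/N+\rho$ give the same distribution of the data.
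\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\theta(\delta)$ be a smooth curve in the parameter space with $\theta(0)=\theta^0$ and $\theta_k'(0)\neq0$. It can be obtained by varying one coordinate of $\tau$. We construct two structures in $\cP$ with parameters $\theta^0$ and $\theta(\delta)$. Let $\mathbf p_0$ and $\mathbf p_1$ be their conditional laws of $y^T$ given $(x^T,y_0)$. All path probabilities will be bounded away from zero. The Kullback--Leibler divergence between the two samples is then at most $Cn\E\|\mathbf p_1-\mathbf p_0\|^2$.

Suppose this divergence is at most $1/2$. By Pinsker's inequality, the two error probabilities of any test between the structures sum to at least $1/2$. It follows that $\mathcal R_n\geq(\theta_k(\delta)-\theta_k^0)^2/16\geq c\delta^2$. This is Le Cam's two-point method (Tsybakov, 2009, Chapter 2).

\emph{Parts 1 and 2.} Put $h=n^{-1/(2s+4)}$ and $\delta=c_1h^{s+1}$, where $c_1\leq1$ is small. Let $D$ be the derivative of $B_{\theta(\delta)}\one/N$ at $\delta=0$, so that $\one'D=0$. Let $\rho_h$ be given by Lemma \ref{lem:weights}(ii) with $B=B_{\theta^0}$. Use the type probabilities $\one/N$ under $\theta(\delta)$, and $\one/N+\delta\rho_h$ under $\theta^0$.

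On any fixed ball of values of $x^T$, we have $\|\delta\rho_h\|_{C^s}\leq Cc_1$. For small $c_1$, the type probabilities are therefore at least $1/(2N)$ and bounded in $C^s$. In part 2, these properties survive integration over $(x_4,\dots,x_T)$, by independence. Since $F_x$ is $s$-regular, both structures satisfy H$(s)$ with an $L$ that does not depend on $n$.

Taylor's formula gives $\mathbf p_1-\mathbf p_0=\delta(D-B_{\theta^0}\rho_h)+O(\delta^2)$. By (\ref{grid}) and Lemma \ref{lem:poly}(ii)--(iii), we may take $\sigma=c\varrho(w)$ in Lemma \ref{lem:weights}. For each $d$, the vector $\Delta=\beta_1^0(e+M\tau^0)$ has a bounded density on $\R^2$. Hence
\[
\E\|\mathbf p_1-\mathbf p_0\|^2\leq C\delta^2\int_{\R^2}\frac{h^4\,dv}{(c^2\|v\|^2+h^2)^2}+C\delta^4\leq C\delta^2h^2=\frac{Cc_1^2}n.
\]
A small $c_1$ makes the divergence at most $1/2$, which proves parts 1 and 2.

\emph{Part 3.} Since $s=0$, the types need only be Lipschitz, and they may depend on $x^T$ in any measurable way. Each type used below is described by finitely many real numbers. We encode these in the scalar $\alpha$ by a Borel injection.

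Compute the nodes at $\theta^0$, and let $\eta_{rt}=\min\{|\gamma^0|,\ \min_{j,j'}|u_{r,j}-u_{t,j'}|\}$. Choose a pair $r<t$ that minimizes $\eta_{rt}$. List $r$ and $t$ first, followed by the other periods in increasing order. For each other period $l$, let $\eta_l$ be the minimum of $\eta_{l'l}$ over the periods $l'$ listed before $l$. Put $\eta=\prod_{l\neq r,t}\eta_l$. We distinguish three cases, with large constants $C_1$ and $C_2$.

\emph{Case 1: $\eta_{rt}\geq C_1\delta$.} Under $\theta(\delta)$, use the single type $G^0$. Under $\theta^0$, use the single type that equals $G^0$ outside $\mathcal I$, is piecewise linear on $\mathcal I$, and takes at each node the value of $G^0$ at the corresponding node for $\theta(\delta)$. The nodes move by $O(\delta)$ and are at least $C_1\delta$ apart. For large $C_1$, the slopes are thus within a factor of two of the slope of $G^0$. By construction, $\mathbf p_0=\mathbf p_1$.

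\emph{Case 2: $\eta_{rt}<C_1\delta$ and $\eta\geq C_2\delta$.} Use the types
\[
v\mapsto G^g(v)+\varepsilon\sum_{l\neq r,t}\ \sum_{j=0}^1a_{l,j}\big(\eta_l-|v-u_{l,j}|\big)_+,\qquad a_{l,j}\in\{0,1\}.
\]
For small $\varepsilon$, these are CDFs whose densities are positive, bounded, and bounded away from zero on $\mathcal I$. The term indexed by $(l,j)$ vanishes at $u_{l,1-j}$ and at the nodes of all periods listed before $l$.

Let $Y$ be the maximum of $|P_\mu|$ over these types, and let $l$ be the last period in the list. Varying $(a_{l,0},a_{l,1})$ moves block $l$ over the vertices of a square of side $\varepsilon\eta_l$ and leaves the other blocks unchanged. Since $P_\mu$ is affine in block $l$, we get $|P_\mu|\leq CY/\eta_l$ when that block is replaced by any point of $[0,1]^2$. Hold that point fixed, and repeat the argument backwards through the list. At the end, $|P_\mu|\leq CY/\eta$ whenever blocks $r$ and $t$ come from some $G^g$ and the other blocks lie in $[0,1]^2$. Equivalence of norms and Lemma \ref{lem:poly}(i) give $Y\geq c\eta\|\mu\|$.

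Now proceed as in the proof of Proposition \ref{prop:two}, with $\sigma=c\eta$. Use uniform type probabilities under $\theta(\delta)$. By Lemma \ref{lem:weights}(i), a correction of norm at most $C\delta/\eta\leq C/C_2$ under $\theta^0$ gives $\mathbf p_0=\mathbf p_1$. For large $C_2$, the corrected probabilities are positive.

\emph{Case 3: $\eta_{rt}<C_1\delta$ and $\eta<C_2\delta$.} Use the single type $G^0$ under both parameters. Then $\|\mathbf p_1-\mathbf p_0\|\leq C\delta$.

Both structures satisfy H$(0)$ for a fixed $L$. It remains to bound the probability of Case 3. The vector $(w_1,\dots,w_T)$ has a bounded density on a bounded cube, so up to a constant factor we may take it to be uniform on that cube. Fix a pair $(r,t)$. Then $P(\eta_{rt}<C_1\delta)\leq C\delta$. Given the indices listed before $l$, we have $P(\eta_l\leq v)\leq Cv$ for all $v>0$. Hence, given $(w_r,w_t)$, a constant multiple of $\eta$ stochastically dominates a product of $T-2$ independent uniform variables on $[0,1]$. Such a product is below $v$ with probability $O(v\log^{T-3}(1/v))$ as $v\to0$. Summing over the pairs $(r,t)$, we obtain
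\[
\E\|\mathbf p_1-\mathbf p_0\|^2\leq C\delta^4\log^{T-3}(1/\delta).
\]
The choice $\delta=c_1\{n(\log n)^{T-3}\}^{-1/4}$ with $c_1$ small completes the proof.
\end{proof}

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}\small
\item Aristodemou, E. (2021). Semiparametric identification in panel data discrete response models. \emph{Journal of Econometrics} 220, 253--271.
\item Bierens, H. J. (1982). Consistent model specification tests. \emph{Journal of Econometrics} 20, 105--134.
\item Bonhomme, S. (2012). Functional differencing. \emph{Econometrica} 80, 1337--1385.
\item Chamberlain, G. (2010). Binary response models for panel data: Identification and information. \emph{Econometrica} 78, 159--168.
\item Chen, S., and H. Zhang (2015). Binary quantile regression with local polynomial smoothing. \emph{Journal of Econometrics} 189, 24--40.
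\item Chen, X., W. Y. Gao, and L. Wen (2025). ReLU-based and DNN-based generalized maximum score estimators. arXiv:2511.19121.
\item Dobronyi, C. R., F. Ouyang, and T. T. Yang (2023). Revisiting panel data discrete choice models with lagged dependent variables. arXiv:2301.09379.
\item Dom\'inguez, M. A., and I. N. Lobato (2004). Consistent estimation of models defined by conditional moment restrictions. \emph{Econometrica} 72, 1601--1615.
\item Evans, L. C. (2010). \emph{Partial Differential Equations}, 2nd ed. American Mathematical Society.
\item Gao, W. Y., and M. Li (2026). Identification of semiparametric panel multinomial choice models with infinite-dimensional fixed effects. \emph{Review of Economics and Statistics}, forthcoming.
\item Gao, W. Y., and R. Wang (2024). Identification in nonlinear dynamic panel models under partial stationarity. arXiv:2401.00264.
\item Honor\'e, B. E., and E. Kyriazidou (2000). Panel data discrete choice models with lagged dependent variables. \emph{Econometrica} 68, 839--874.
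\item Honor\'e, B. E., and A. Lewbel (2002). Semiparametric binary choice panel data models without strictly exogeneous regressors. \emph{Econometrica} 70, 2053--2063.
\item Honor\'e, B. E., and M. Weidner (2025). Moment conditions for dynamic panel logit models with fixed effects. \emph{Review of Economic Studies} 92, 3112--3137.
\item Horowitz, J. L. (1992). A smoothed maximum score estimator for the binary response model. \emph{Econometrica} 60, 505--531.
\item Horowitz, J. L. (1993). Optimal rates of convergence of parameter estimators in the binary response model with weak distributional assumptions. \emph{Econometric Theory} 9, 1--18.
\item Khan, S., M. Ponomareva, and E. Tamer (2023). Identification of dynamic binary response models. \emph{Journal of Econometrics} 237.
\item Manski, C. F. (1987). Semiparametric analysis of random effects linear models from binary panel data. \emph{Econometrica} 55, 357--362.
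\item Mbakop, E. (2023). Identification in some discrete choice models: A computational approach. arXiv:2305.15691.
\item Ouyang, F., and T. T. Yang (2025). Semiparametric estimation of dynamic binary choice panel data models. \emph{Econometric Theory}. First posted on arXiv in February 2022.
\item Pakes, A., J. Porter, M. Shepard, and S. Calder-Wang (2021). Unobserved heterogeneity, state dependence, and health plan choices. NBER Working Paper 29025.
\item Pinelis, I. (1994). Optimum bounds for the distributions of martingales in Banach spaces. \emph{Annals of Probability} 22, 1679--1706.
\item Seo, M. H., and T. Otsu (2018). Local M-estimation with discontinuous criterion for dependent and limited observations. \emph{Annals of Statistics} 46, 344--369.
\item Tsybakov, A. B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.
\end{list}

\end{document}
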